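# The irreducible families containing a toric Gorenstein singularity

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

**(1.1)** Let $P$ be a lattice polytope and $Y$ the affine toric Gorenstein variety defined by the cone over $P$. For isolated singularities, Altmann [A1] showed that the components of the versal base correspond to the maximal Minkowski decompositions of $P$. In general, $T^1_Y$ occupies infinitely many multidegrees. In [A2] he built one-parameter families in the individual degrees, and asked which of them share an irreducible component and how they fit together there.

Mirror symmetry suggests an answer in terms of Laurent polynomials with Newton polytope $P$ and their mutations (cf. [ACGK], [I], [CKPT]). For threefolds, Corti, Filip and Petracci [CFP] conjectured such a description of the smoothing components. Filip [F1] constructed a multi-parameter family from each polynomial in two variables, and conjectured that all components come from maximally mutable polynomials. Smoothings of toric Fano threefolds are constructed in [CHP]. In higher dimension, the components are known for the degrees on a single ray [F2], and terminal fourfolds are unobstructed [FZ]. These papers leave open whether a deformation mixing different degrees must come from a Laurent polynomial.

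**(1.2)** We prove that over a normal base it must, in every dimension and for every $P$. Each Laurent polynomial $f$ with Newton polytope $P$ gives a deformation of $Y$ over a smooth base $S_f$, whose coordinates are the mutations of $f$. The main result, Theorem (2.4), says that *finitely many of these families induce every deformation of $Y$ over a normal base*. It has two consequences.

- Altmann's first question is answered in all dimensions. His families lie on a common component exactly when a single Laurent polynomial admits all the corresponding mutations (6.2).
- Every irreducible component of the $\mathbb Q$-Gorenstein deformation space of any toric Fano variety has smooth normalization, with the mutations of a Laurent polynomial as coordinates. This polynomial determines the component ((6.3), (6.4)).

We do not describe the nilpotent structure of the versal base, and we do not decide which general fibers are smooth.

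**(1.3)** In §3 we attach to $f$ a differential graded Lie algebra, built from Borisov's vertex algebra [B], whose Maurer–Cartan elements deform $Y$. In §4 we show that it is unobstructed. The proof moves each obstruction into the Gorenstein degree, where an argument of Tian–Todorov type (cf. [IM]) applies. In §5 we start from an arbitrary deformation and count formal discs in it. The numbers of discs are the coefficients of $f$, and a trace over the discs is the required Maurer–Cartan element. That mirror polynomials should count discs is a familiar idea (cf. [Au], [CFP]); as in [KY], our counts use no virtual classes.

## 2 Mutations and Minkowski families

**(2.1)** *Notation:* Let $N,M$ be dual lattices of rank $n$, and let $R^*\in M$ be primitive. Let $P\subseteq[R^*=1]\subseteq N_{\mathbb R}$ be a lattice polytope of dimension $n-1$, let $\sigma$ be the cone over $P$, and put $Y=\operatorname{Spec}\mathbb C[\sigma^\vee\cap M]$. We write $x^s$ $(s\in M)$ and $y^v$ $(v\in N)$ for the characters of the tori $T=\operatorname{Spec}\mathbb C[M]$ and $T^\vee=\operatorname{Spec}\mathbb C[N]$, and put $u=x^{R^*}$. For $R\in M$, let $k(R)$ be the maximum of $R$ on $P$. For a polytope $Q$, put $Q(r)=\min\langle Q,r\rangle$.

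Throughout, $(\Lambda,\mathfrak m)$ is a complete noetherian local $\mathbb C$-algebra with residue field $\mathbb C$. For a vector space $E$ we put $E[[\Lambda]]=\varprojlim E\otimes\Lambda/\mathfrak m^l$. Deformations over $\Lambda$ are formal, and statements about them are read modulo each $\mathfrak m^l$. A deformation is *graded* if it is equivariant for an action of $T$ on $\Lambda$.

**(2.2)** Every deformation of $Y$ is given by a subalgebra $B\subseteq\mathbb C[M][[\Lambda]]$ which contains $u$ and has a $\Lambda$-basis $\theta_r\equiv x^r \pmod{\mathfrak m}$, $r\in\sigma^\vee\cap M$. Indeed, lift $u$, invert it, and lift the other members of a basis of characters. By flatness this identifies the localization with $\mathbb C[M][[\Lambda]]$. For an equivariant deformation, the lifts can be chosen homogeneous.

Let $Q\subseteq R^\perp\cap R^{*\perp}$ be a lattice polytope which gives a Minkowski summand of $\sigma\cap[R=1]$. In our terms, the one-parameter family of [A2, (3.2), (3.5)] has the basis
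$$\theta_r=x^r(1+tx^{-R})^{-Q(r)}.$$
To see this, substitute $x^R$ and $x^R+t$ for the two monomials whose difference is the parameter there. We call it *the family $(R,Q)$*.

**(2.3)** Let $f\in\mathbb C[N]$ have Newton polytope $P$. Given $R$ with $k(R)\ge1$, write $f=\sum_jf_j$ with $f_j$ supported on $[R=j]$.

**Definition:** *We call $f$ $(R,h)$-mutable if $h^j$ divides $f_j$ for all $j\ge1$. A mutation of $f$ is such a pair $(R,h)$ with $h\in\mathbb C[N]$ irreducible, taken up to units. We call $f$ maximally mutable if no polynomial with Newton polytope $P$ has a strictly larger set of mutations.*

Since $h$ divides $f_{k(R)}$, we may and do assume that its Newton polytope lies in $R^\perp\cap R^{*\perp}$.

Let $R$ be primitive and let $(R,h_i)$ be the mutations in degree $R$. Let $Q_i$ be the Newton polytope of $h_i$, and let $n_i$ be maximal such that $f$ is $(R,h_i^{n_i})$-mutable. The mutations on the ray through $R$ are then the $(\nu R,h_i)$ with $1\le\nu\le n_i$. Give each a parameter and put
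$$\theta_r=x^r\prod_ip_i^{-Q_i(r)},\qquad p_i=1+\sum_{\nu=1}^{n_i}t_{\nu R,h_i}\,x^{-\nu R}.\tag{1}$$

Let $S_f$ be the formal affine space with one coordinate $t_{R,h}$ of degree $R$ for each mutation, except that in each degree with $k(R)=1$ one of these coordinates, if there are any, is set to zero. Its dimension may be infinite. A deformation over $S_f$ is a compatible system of deformations over the finite-dimensional coordinate subspaces. A map $\operatorname{Spf}\Lambda\to S_f$ is a family of elements of $\mathfrak m$ tending to zero.

**(2.4) Theorem:**

*(a) For every $f$ with Newton polytope $P$ there is a graded deformation of $Y$ over $S_f$. On the coordinates belonging to any one ray it is given by (1).*

*(b) There is a finite set $\mathcal L(P)$ of such polynomials, with non-negative integral coefficients and coefficient $1$ at the vertices, with the following property. Every deformation of $Y$ over a normal $\Lambda$ is induced by a map $\operatorname{Spf}\Lambda\to S_f$ with $f\in\mathcal L(P)$. If the deformation is equivariant for a closed subgroup of $T$, it is induced equivariantly.*

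*(c) If $f'$ also has Newton polytope $P$ and admits every mutation of $f$, then every deformation induced from $S_f$ is induced from $S_{f'}$. Hence finitely many maximally mutable polynomials induce all deformations over normal bases.*

Parts (a) and (c) are proved in (4.4) and (4.5), and part (b) in §5.

## 3 The Lie algebra of a Laurent polynomial

**(3.1)** Let $\mathcal F$ be the differential supercommutative algebra freely generated over $\mathbb C[M]\otimes\mathbb C[\sigma\cap N]$ by even elements $\alpha_m$ and odd elements $\varphi_m$, additive in $m\in M\oplus N$, subject to
$$\partial x^s=\alpha_sx^s,\qquad\partial y^v=\alpha_vy^v.$$
The letters $s$ and $v$ denote elements of $M$ and $N$, and we speak accordingly of $M$-variables and $N$-variables. Put $a(w)=e^{w\partial}a$.

The space $\mathcal F$ is a vertex subalgebra of the lattice vertex algebra of $M\oplus N$ tensored with free fermions (cf. [K], [B]). Its products $a*_zb=\sum_ja_{(j)}b\,z^{-j-1}$ are given by Wick's rule. One forms $a(z)\,b$ and makes all contractions between the two factors, where
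$$\log x^s(w)\,\log y^v(w')\sim\langle v,s\rangle\log(w-w'),\qquad\varphi_s(w)\,\varphi_v(w')\sim\frac{\langle v,s\rangle}{w-w'}.$$
For example, $y^v(w')$ in one factor replaces $x(w)$ by $x(w)(w-w')^v$ in the other. We use the commutator formula $[a_{(i)},b_{(j)}]=\sum_l\binom il(a_{(l)}b)_{(i+j-l)}$.

There are three gradings.

- The *charge* is the exponent of $x$. The part of charge $s$ is written $\mathcal F(s)$.
- The *degree* is $1$ on $\partial^j\varphi_v$, is $-1$ on $\partial^j\varphi_s$, and is $0$ on the even variables.
- The *weight* is $\langle v,s+R^*\rangle$ on $x^sy^v$, is $1$ on $\alpha_m$ and $\varphi_s$, and is $0$ on $\varphi_v$. It is raised by one by $\partial$, and we indicate it by a lower index.

Let $\mathcal I\subseteq\mathcal F$ be the ideal spanned by the terms containing some $y^v$ with $v\ne0$.

**(3.2)** For dual bases $s_i,v_i$ put $G=\sum\alpha_{v_i}\varphi_{s_i}-\partial\varphi_{R^*}$ and
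$$d=\Big(\sum\alpha_{s_i}\varphi_{v_i}\Big)_{(0)},\qquad\delta=G_{(0)},\qquad\Delta=G_{(1)}.$$
Then $d$ and $\delta$ commute with $\partial$. They are odd derivations of the commutative product and of all vertex products. We have
$$dy^v=\varphi_vy^v,\quad d\varphi_s=\alpha_s,\quad\delta x^s=\varphi_sx^s,\quad\delta\varphi_v=\alpha_v,\quad dx^s=d\varphi_v=\delta y^v=\delta\varphi_s=0.$$
Wick's rule shows that the modes of $G$ anticommute, that $d^2=0$ and $[d,\delta]=\partial$, and that $[d,\Delta]$ is the weight operator. Since $R^*=1$ on $P$, the polar part of $df*_zG$ is $-f/z^2$. Hence $(df)_{(0)}G=0$, and
$$D=d+(df)_{(0)}\quad\text{satisfies}\quad D^2=0,\quad[D,\delta]=\partial,\quad[D,\Delta]=\text{weight}.$$
In particular, all $D$-cohomology has weight zero.

The same definitions apply to a face of $P$ and the restriction of $f$ to it, the lattices being unchanged. Discarding the $y^v$ outside the cone over the face is a homomorphism compatible with all these operators. Except for the statements marked ($\dagger$), paragraphs (3.3)–(3.5) and (4.2) also apply to faces.

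**(3.3)** The $N$-variables generate an algebra $\Omega$ of differential forms on the space of arcs $y(w)$ in $T^\vee$, with $\varphi_v=d\log y^v$. For $s=-R$ put
$$F_s=\operatorname{Res}_wf\big((-w)^sy(w)\big)\,dw=\sum_{j\ge1}\frac{(-1)^j}{(j-1)!}\,\partial^{j-1}f_j,\qquad U_s=\{F_s=-1\}.$$
Only finitely many jets occur in $F_s$, and the others do not affect cohomology. By Wick's rule, $D$ acts on $\Omega x^s$ as $d+dF_s\wedge$. Likewise, $\Delta$ acts as contraction with the generator of the action
$$y(w)\mapsto\lambda^{s+R^*}y(\lambda w),\qquad\lambda\in\mathbb C^*.\tag{2}$$

**Proposition:** *If $s\in\sigma^\vee$, then $\mathcal I(s)$ is acyclic. Otherwise $H^p(\mathcal I(s))=0$ for $p\le0$, the class of $Dx^s$ is a basis of $H^1(\mathcal I(s))$, and*
$$H^{p+1}(\mathcal I(s))=H^p(U_s,\mathbb C).\tag{$\dagger$}$$

**Proof:** Filter by the number of factors $\partial^j\alpha_m,\partial^j\varphi_m$ with $m\in M$. In the associated graded complex these variables form a Koszul complex with cohomology $\mathbb C$. So we may replace $\mathcal I(s)$ by $(\Omega\cap\mathcal I)x^s$.

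The rest is Dwork's comparison. Give $y^v$ the height $\langle v,R^*\rangle$, and let $\iota$ be contraction with the corresponding Euler field. Then $[d,\iota]=j$ in height $j$. This settles the case $s\in\sigma^\vee$, where $F_s=0$.

Otherwise, call a form basic if $\iota$ kills it. For $\omega$ of height $j\ge1$ put
$$\rho(\omega)=(-1)^j(j-1)!\;\iota\omega/F_s^{\,j}.$$
One checks that $\rho D=-d\rho$, and $\rho$ maps onto the basic forms of height zero in $\Omega[1/F_s]$. The forms $\beta$ and $D\beta$, with $\beta$ basic of positive height, span an acyclic subcomplex of $\ker\rho$. Modulo this subcomplex, $d\beta\equiv-d(F_s\beta)/(j+1)$ for $\beta$ of height $j$. So every form is congruent to some $d\beta$ with $\beta$ basic and homogeneous, and $\rho(d\beta)=0$ forces $\beta=0$. Hence $\rho$ is a quasi-isomorphism. As $\rho(dF_s)=-1$, the claims for $p\le1$ follow.

The target of $\rho$ consists of the logarithmic forms on the affine open set $\{F_s\ne0\}$ in the product of $\operatorname{Proj}\mathbb C[\sigma\cap N]$ with the space of higher jets. The complement of the toric boundary in this set is $U_s$. On a toric resolution $\pi$ the sheaves of logarithmic forms are free, and $R\pi_*\mathcal O=\mathcal O$. So ($\dagger$) follows from the theorem that the logarithmic de Rham complex of a normal crossing pair computes the cohomology of the complement [D]. $\Box$

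**(3.4)** The zero modes $a_{(0)}$ with $a\in\mathcal I_1$ form a differential graded Lie algebra
$$\mathfrak g=\mathfrak g_f=\mathcal I_1/\partial\mathcal I_0,$$
with bracket $a_{(0)}b$ and differential $D$. For $a\in\mathcal F_0$ put $\widehat a=(\delta a)_{(0)}$. Since $\mathcal I_1$ is acyclic, $\partial$ is injective on $\mathcal I$, and $[D,\delta]=\partial$, the map $a\mapsto\widehat a$ gives isomorphisms $H^{p+1}(\mathcal I_0)\cong H^p(\mathfrak g)$.

Let $\mathfrak h$ be the Lie algebra of those $a\in\mathcal F_1/\partial\mathcal F_0$ of degree zero with $Da\in\mathfrak g$. It contains $\mathfrak g^0$ and all $\widehat{\varphi_vx^s}$. By *gauge equivalence* we mean conjugation of $D+\gamma$ by exponentials of elements of $\mathfrak h[[\Lambda]]$ vanishing modulo $\mathfrak m$.

**Lemma** ($\dagger$)**:** *Modulo $D\mathfrak h$, the space $H^1(\mathfrak g)$ is spanned by the classes $dh/h\in H^1(U_{-R})$ belonging to the coordinates $t_{R,h}$ of $S_f$.*

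**Proof:** Let $s=-R$ and $k=k(R)\ge1$. The variety $U_s$ is a hypersurface complement in the product of a torus and an affine space. So $H^1(U_s)$ is spanned by the $\varphi_v$ and the logarithmic differentials of the irreducible factors of $F_s$. The classes $\varphi_v$ come from $D\widehat{\varphi_vx^s}$. The equation $F_s=-1$ lets us omit one factor.

For $k=1$ we have $F_s=-f_1$, and we are done. For $k\ge2$, the function $F_s$ is affine linear in the jets of order $k-1$, and its derivative in the direction $R^*$ is $\pm f_k$. So all factors but one divide $f_k$. An irreducible $h\in\mathbb C[N]$ divides $F_s$ exactly when it divides each $\partial^{j-1}f_j$. By Euler's identity, this means that all derivatives of $f_j$ of order less than $j$ vanish on $\{h=0\}$, that is, $h^j\mid f_j$. $\Box$

**(3.5)** A *Maurer–Cartan element* is a $\gamma\in\mathfrak g^1[[\Lambda]]$ vanishing modulo $\mathfrak m$ with $D\gamma+\frac12[\gamma,\gamma]=0$. It gives a deformation of $Y$ as follows.

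By (3.3), the complex $C=\mathbb C[M]\oplus\mathcal I_0$ has $H^0=\mathbb C[\sigma^\vee\cap M]$ and $H^{\pm1}=0$. By induction on length, $A\mapsto H^0(C\otimes A,D+\gamma)$ is exact on $\Lambda$-modules of finite length. Hence
$$B_\gamma=H^0(C[[\Lambda]],D+\gamma)$$
is flat, commutes with base change, and reduces to $\mathbb C[\sigma^\vee\cap M]$. Since $H^0(\mathcal I)=0$, it embeds in the quotient $\mathbb C[M][[\Lambda]]$. It is a subalgebra, because $D+\gamma$ is a derivation of $a_{(-1)}b$, and this product induces the usual one on $\mathbb C[M]$. Gauge equivalence changes $B_\gamma$ by an automorphism of $\mathbb C[M][[\Lambda]]$.

**Lemma:** *Let $V\in\mathcal I_1[[\Lambda]]$ have degree zero, with $V\equiv f\pmod{\mathfrak m}$ and $(dV)_{(0)}V=0$. Then $\gamma=(dV-df)_{(0)}$ is a Maurer–Cartan element. Moreover, $B_\gamma$ contains every $g\in\mathbb C[M][[\Lambda]]$ for which $g*_wV$ has no pole.*

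**Proof:** Applying $d$ gives $(dV)_{(0)}dV=0$, which implies the Maurer–Cartan equation. Since $dg=0$, the product $g*_wdV$ has no pole. By skew-symmetry, $(dV)_{(0)}g=0$. $\Box$

**(3.6) Proposition:** *The elements (1), for $r\in\sigma^\vee\cap M$, form a basis of $B_\gamma$ for a graded Maurer–Cartan element $\gamma$. Its linear term in $t_{\nu R,h_i}$ has class $\pm dh_i/h_i$.*

**Proof:** Consider the vertex algebra generated by $x^{\pm R}$, $\varphi_R$ and all $y^v,\varphi_v$ with $v\in N$. It is stable under $d$ and $\delta$. The elements $h_i$ and $dh_i$ are central in it, so we may invert the $h_i$. Put
$$J=\sum_i\delta\big(\log p_i\cdot dh_i/h_i\big),\qquad V=\exp(-J_{(0)})f.$$
As $dJ$ lies in the image of $\partial$, the automorphism $\exp(-J_{(0)})$ commutes with $d$. So $(dV)_{(0)}V=0$.

Let $j=\langle v,R\rangle$. The automorphism multiplies $y^v$ by $\exp(-\operatorname{Res}J(w)\,dw)$, where $x^R(w)$ is replaced by $x^R(w)w^j$. For $j\le0$ the residue vanishes. For $j>0$, Weierstrass preparation writes $p_i$ as a unit times $\prod(1-w'/w)$, with $n_ij$ roots $w'$. We treat the roots as indeterminates, since only their power sums and the differentials of these occur. Taking residues gives
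$$V=\sum_{j\le0}f_j+\sum_{j>0}\frac{f_j}{\prod_ih_i^{n_ij}}\;\prod_i\prod_{w'}\big(h_i(w')+\delta w'\cdot(dh_i)(w')\big).$$
This has no denominators, and its exponents of $y$ lie in $P$. So Lemma (3.5) applies.

For $j>0$, a term of $V$ contains $y^{v_0}\prod y^q(w')$, where $q\in Q_i$ and $v_0+j\sum n_iQ_i\subseteq P$. Contraction turns $\theta_r(w)$ into a unit times
$$w^{\langle v_0,r\rangle+j\sum n_iQ_i(r)}\prod(w-w')^{\langle q,r\rangle-Q_i(r)}.$$
For $j\le0$ it gives a unit times $w^{\langle v,r\rangle}$. All exponents are non-negative, so $\theta_r\in B_\gamma$. These elements lift a basis, hence form one.

Finally, the linear term of $\gamma$ is that of $((df)_{(0)}J)_{(0)}$. This identity holds in $\mathfrak g$, because $\partial$ raises pole orders along $h_i$. Its coefficient at $t_{\nu R,h_i}$ is $-\widehat a$, where $a=dF_s\wedge(dh_i/h_i)\,x^s$ and $s=-\nu R$. We have $\rho(a)=-dh_i/h_i$. $\Box$

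## 4 Vanishing of the obstructions

**(4.1)** Let $A'\to A$ be a small extension of local Artin algebras with kernel $\mathbb C\varepsilon$. If $\gamma\in\mathfrak g^1\otimes\mathfrak m_{A'}$ satisfies $D\gamma+\frac12[\gamma,\gamma]=\varepsilon o$, we call $[o]\in H^2(\mathfrak g)$ an *obstruction class*. It is unchanged by gauge equivalence.

**Theorem:** *All obstruction classes of $\mathfrak g$ vanish.*

**(4.2) Lemma:** *Every obstruction class is killed by $\Delta$, and its component of charge $-R^*$ is zero.*

**Proof:** Let $\mathfrak g^{\rm all}$ be the weight zero part of the Lie algebra of modes $\mathcal I[z^{\pm1}]/(\partial+\partial_z)$. It is spanned by the classes $a_{(j)}$ of $az^j$ with $a\in\mathcal I_{j+1}$. Those with $j\ge0$ span a subalgebra $\mathfrak g^+$. We have
$$\mathfrak g^{\rm all}=\mathfrak g^+\oplus\{a_{(-1)}\mid a\in\mathcal I_0\},$$
and $\mathfrak g^+$ is the annihilator of $1\in\mathcal F$. The operator $\Delta$ acts as the derivation $a_{(j)}\mapsto(\Delta a)_{(j)}+(\delta a)_{(j+1)}$. As in (3.4), $a\mapsto\widehat a$ is a quasi-isomorphism $\mathcal I_0\to\mathfrak g^+$ of degree $-1$. It anticommutes with $\Delta$. So we may work in $\mathfrak g^+$.

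Adjoin a variable $\hbar$ of degree two, completing separately in each charge, and put $D_\hbar=D+\hbar\Delta$.

*Step 1: $\mathfrak g^+((\hbar))$ is unobstructed.* The complex $\mathfrak g^{\rm all}((\hbar))$ is the cone of $a\mapsto\hbar\widehat a$, so it is acyclic. A Maurer–Cartan element $\gamma$ of $\mathfrak g^+((\hbar))$ over $A$ therefore satisfies $D_\hbar+\gamma=e^aD_\hbar e^{-a}$ for some $a\in\mathfrak g^{\rm all}((\hbar))\otimes\mathfrak m_A$. Since $\gamma\cdot1=0$, the element $e^{-a}1$ is a $D_\hbar$-cocycle.

Lift it to a cocycle $1+b$ with $b\in\mathcal I_0((\hbar))\otimes\mathfrak m_{A'}$, and lift $a$ to $a'$. Adding a term $\varepsilon c_{(-1)}$ to $a'$, we achieve $e^{-a'}1=1+b$. Then $e^{a'}D_\hbar e^{-a'}-D_\hbar$ is a Maurer–Cartan lift of $\gamma$. It kills $1$, so it lies in $\mathfrak g^+((\hbar))$.

*Step 2.* The space $\mathcal I_0(-R^*)$ consists of forms on $T^\vee$ times $x^{-R^*}$, and $\Delta$ vanishes on it by (2). So in charge $-R^*$ the cohomology of $\mathfrak g^+[[\hbar]]$ has no $\hbar$-torsion. By Step 1, the obstruction classes of $\mathfrak g^+[[\hbar]]$ vanish in this charge.

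*Step 3: Up to gauge, each Maurer–Cartan element $\gamma$ of $\mathfrak g^+$ is the constant term of one of $\mathfrak g^+[[\hbar]]$.* By induction, assume this modulo $\varepsilon$, and choose a lift with constant term $\gamma$. Its curvature is $\varepsilon\hbar c$, where $c$ is a cocycle of degree zero. We have to make $c$ exact.

In charge $-R^*$ it is exact by Step 2. In any other charge $s$, Proposition (3.3) shows that the class of $c$ is determined by its constant term, which is a multiple of $[D\widehat{x^s}]$. A gauge transformation adds $\varepsilon D\widehat{\varphi_vx^s}$ to $\gamma$, and thus adds
$$\Delta D\widehat{\varphi_vx^s}=\langle v,s+R^*\rangle\,D\widehat{x^s}$$
to $c$. A suitable $v\in N\otimes\mathbb C$ kills the class.

Hence every obstruction class of $\mathfrak g^+$ is the constant term of one of $\mathfrak g^+[[\hbar]]$. Both assertions follow. $\Box$

**(4.3) Proof** (of Theorem (4.1))**:** Fix $s=-R$ with $k=k(R)\ge1$. Represent the charge $s$ component of an obstruction class by $\widehat a$, where $a\in\Omega x^s$ is a cocycle of weight zero. By (4.2), $\Delta a$ is exact. Let $a'$ be the restriction of $a$ to the face $P'=P\cap[R=k]$. Put $s'=R-R^*$ and $U'=\{f_k=1\}\subseteq T^\vee$.

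*Step 1: Moving to the Gorenstein degree.* Choose $v$ with $\langle v,s\rangle\ne0$. Since $s'\ge0$ on $P'$, the element $b=\varphi_vx^{s'}$ is a cocycle for the face. So $\widehat b$ acts on the Lie algebra of the face as a derivation commuting with $D$. Such a derivation sends obstruction classes to obstruction classes: apply $1+\varepsilon'\widehat b$ with $\varepsilon'^2=0$, and take the coefficient of $\varepsilon\varepsilon'$. By (4.2) for the face, $\widehat b\,a'$ is exact.

The commutator formula gives the identity (cf. [LZ])
$$\widehat b\,a'=\Delta(b_{(-1)}a')+b_{(-1)}\Delta a'-(\Delta b)_{(-1)}a'.$$
The first term vanishes, as it has charge $-R^*$. The second is exact. Since $\Delta b=-\langle v,s\rangle x^{s'}$, we conclude that $(x^{s'})_{(-1)}a'$ is exact.

By Wick's rule, this product is the pull-back of $a'$ along $i:y_0\mapsto y_0(1-w)^{s'}$. The map $i$ pulls the function $F_s$ of the face back to $-f_k$. So $i^*\rho(a')$ is exact on $U'$.

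*Step 2: Leaving the face.* Put $\mu=kR^*-R$, which is non-negative on $P$ and vanishes exactly on $P'$. Define $i_\tau:U'\to U_s$ by
$$i_\tau(y_0)=\tau^\mu\,y_0\,(1-w)^{s'}(1+cw^{k-1})^{R^*}.$$
For $k=1$ we take $c=0$. For $k\ge2$ the last factor adds $(-1)^kc$ to $F_s$, so a unique $c\in\tau\,\mathcal O(U')[\tau]$ makes $F_s=-1$.

The pull-back of $\rho(a)$ has the form $\omega(\tau)+d\log\tau\wedge\omega'(\tau)$, with $\omega,\omega'$ polynomial in $\tau$ and $\omega(0)=i^*\rho(a')$. It is closed, so $\tau\partial_\tau\omega=d\omega'$. Hence $i_1^*\rho(a)$ is exact.

*Step 3.* If $k=1$, then $i_1$ is a homotopy equivalence and we are done. Let $k\ge2$, and let $U^\circ\subseteq U_s$ be the open set where $f_k(y(0))\ne0$. It is a bundle of affine spaces over $W=\{f_k\ne0\}\subseteq T^\vee$.

Combine $i_1$ with the action (2) to obtain a map $\mathbb C^*\times U'\to U^\circ$. It pulls the invariant form $\rho(a)$ back to
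$$i_1^*\rho(a)\pm d\log\lambda\wedge i_1^*\rho(\Delta a),$$
which is exact. Its composite with $U^\circ\to W$ is finite étale of degree $k-1$, hence injective on cohomology. So $\rho(a)$ is exact on $U^\circ$.

The kernel of $H^2(U_s)\to H^2(U^\circ)$ is spanned by classes of divisors. These vanish, because $\operatorname{Pic}U_s=0$. Thus $[a]=0$. $\Box$

**(4.4) Proof of Theorem (2.4)(a):** Prescribe the element of (3.6) on the coordinates of each ray. By (4.1), the Maurer–Cartan equation can then be solved homogeneously for the mixed monomials, one at a time. We obtain a graded solution $\gamma_f$ over $S_f$, and $B_{\gamma_f}$ is the required deformation. $\Box$

**Corollary:** *Every Maurer–Cartan element of $\mathfrak g_f$ over $\Lambda$ is gauge equivalent to a pull-back of $\gamma_f$. This also holds equivariantly.*

**Proof:** If two solutions agree modulo $\mathfrak m^l$, their difference modulo $\mathfrak m^{l+1}$ is a cocycle. By Lemma (3.4), it is removed by correcting the coordinates and the gauge. Fixed graded linear splittings make these corrections equivariant. $\Box$

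**(4.5) Proof of Theorem (2.4)(c):** In $N\oplus\mathbb Ze$ consider $\tilde f=f+y^ef'$, with Newton polytope $P+[0,e]$. Let $\tilde{\mathfrak g},\mathfrak g_0,\mathfrak g_1$ be the Lie algebras of this polytope and of its faces $P$ and $P+e$, keeping only the charges in $M=e^\perp$. We have homomorphisms
$$\mathfrak g_f\to\mathfrak g_0\leftarrow\tilde{\mathfrak g}\to\mathfrak g_1\leftarrow\mathfrak g_{f'},$$
the outer ones induced by $v\mapsto v$ and $v\mapsto v+\langle v,R^*\rangle e$. All four induce the identity on $H^0(C)=\mathbb C[\sigma^\vee\cap M]$, so they preserve the algebras $B_\gamma$.

In the complexes of (3.3), the outer maps only adjoin the $\partial^j\alpha_e$ and $\partial^j\varphi_e$, whose cohomology is spanned by $1$ and $\varphi_e$. So they are surjective on $H^1$ modulo gauge. The same holds for $\tilde{\mathfrak g}\to\mathfrak g_0$, because every mutation of $f$ is one of $\tilde f$. As $\tilde{\mathfrak g}$ and $\mathfrak g_{f'}$ are unobstructed, the argument of (4.4) carries any Maurer–Cartan element of $\mathfrak g_f$, up to gauge, through the diagram to $\mathfrak g_{f'}$.

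Finally, the polynomials supported on $P$ which admit a given set of mutations form a finite-dimensional linear space. So one can enlarge the set of mutations only finitely often. $\Box$

## 5 Counting discs

**(5.1)** Fix a deformation $B$ as in (2.2), over a normal $\Lambda$. Let $\mathcal O$ be an algebra over some $\Lambda/\mathfrak m^l$, let $p\in\mathcal O[w]$ be monic, and let $\mathcal O_p$ be the $p$-adic completion of $\mathcal O[w]$. Fix $x\in T(\mathcal O_p)$ and $v\in N$.

**Definition:** *A disc of class $v$ over $(x,p)$ is a point $\psi\in T(\mathcal O[w,1/p])$ such that*

- *(i) $\psi^{R^*}=p$, and at infinity $\psi=w^v\exp\big(\sum_{j\ge1}c_jw^{-j}\big)$ with $c_j\in N\otimes\mathcal O$;*
- *(ii) $g(x\psi)\in\mathcal O_p$ for all $g\in B$.*

*Discs are represented by a finite $\mathcal O$-algebra.* Indeed, choose a basis $s_i$ of $M$ and a number $\nu$ with $u^\nu x^{\pm s_i}\in B$ modulo $\mathfrak m^l$. By (i) and (ii), the $p^\nu\psi^{\pm s_i}$ are monic polynomials with product $p^{2\nu}$. Such factorizations are represented by a finite algebra, and the remaining conditions are closed.

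Passing to the limit over $l$, we obtain a finite *disc algebra* over any noetherian $\mathfrak m$-adically complete base. It commutes with base change.

**(5.2)** Let $\mathcal E\subseteq\mathcal F$ be the ring of even $M$-variables, with fraction field $E$. It carries the universal arc $x(w)$. We use the Taylor coefficients $X$ of $\log x(w)$ as coordinates. Take $p=w$, and let $\Psi_v$ be the finite set of points of the disc algebra of class $v$ with values in an algebraic closure of $\operatorname{Frac}E[[\Lambda]]$. Put
$$f=\sum_v\#\Psi_v\cdot y^v.$$

To compute with discs, choose a local embedding $\Lambda\subseteq\kappa[[t]]$, where $\kappa\supseteq\mathbb C$ is a field, by means of a discrete valuation dominating $\Lambda$. By Chevalley's lemma, the $t$-adic topology induces the $\mathfrak m$-adic one. Let $L$ be an algebraic closure of $E_\kappa=\operatorname{Frac}(E\otimes\kappa)$. After replacing $t$ by a root, all $\psi\in\Psi_v$ are defined over $L[[t]]$. Their coefficients $c_j$ are divisible by $t$ and tend to zero. The derivations $\partial/\partial X$ extend to $L[[t]]$.

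**Lemma:** *The polynomial $f$ has Newton polytope $P$ and vertex coefficients $1$. It belongs to a finite set $\mathcal L(P)$ depending only on $P$.*

**Proof:** Modulo $t$, a disc is $w^v$. So $v\in P$ by (i) and (ii). The number $\#\Psi_v$ is bounded by the length of the special fiber of the disc algebra, which depends only on $P$ and $v$.

Let $v$ be a vertex. The corresponding toric chart of $Y$ is smooth with $u$ as a coordinate, so its deformation is trivial. Hence there is an automorphism $g\equiv\mathrm{id}$ of $T$ over $\Lambda$, fixing $u$, such that (ii) says $x\psi=g(w^vx')$ for an arc $x'$ in $T$. The map sending $x'$ to the regular factor $x$ of $g(w^vx')$ is the identity modulo $\mathfrak m$, hence bijective. So $\#\Psi_v=1$. $\Box$

**(5.3)** We need the classical regularity of traces of differential forms.

**Lemma:** *Let $\mathcal O\supseteq\mathbb Q$ be a noetherian normal domain with derivations $\partial_1,\dots,\partial_q$. If $b_0,\dots,b_q$ are integral elements of a finite extension of its fraction field, then $\operatorname{tr}\big(b_0\det(\partial_ib_j)_{i,j\ge1}\big)\in\mathcal O$.*

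**Proof:** Localize at a prime of height one, strictly henselize and complete. The extension becomes a product of extensions $K[[\pi]]\subseteq K[[\varpi]]$ with $\varpi^e=\pi$. Each $\partial_i$ is a multiple of $\partial/\partial\pi$ plus a derivation preserving $K[[\varpi]]$. So the determinant lies in $\varpi^{1-e}K[[\varpi]]$, whose traces lie in $K[[\pi]]$. $\Box$

For $\tau=\sum c_jw^{-j}$ put $[\tau]=\operatorname{Res}\sum_j\varphi_{c_j}(w)\,w^{-j}dw$, where $\varphi_c(w)$ is extended linearly in $c$. For a disc $\psi=w^ve^\tau$ define
$$W_\psi=y^v\exp(-\delta[\tau]),\qquad V=\sum_v\sum_{\psi\in\Psi_v}W_\psi.$$
Here $\delta$ acts on $L[[t]]$ by the chain rule, and the series converge $t$-adically.

**Proposition:** *$V$ is an element of $\mathcal I_1[[\Lambda]]$ of degree zero, and $V\equiv f\pmod{\mathfrak m}$. It is invariant if $B$ is equivariant.*

**Proof:** Each coefficient of $V$, with respect to the $N$-variables and the odd $M$-variables, is a combination of traces as in the lemma. Let $\mathfrak p$ be a prime of height one in the factorial ring $\mathcal E$. Then $\mathcal E_{\mathfrak p}[[\Lambda]]$ is noetherian, local, and formally smooth over $\Lambda$. By André's theorem, a formally smooth local homomorphism from a complete noetherian local ring to a noetherian local ring is regular. So $\mathcal E_{\mathfrak p}[[\Lambda]]$ is normal.

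The $c_j$ are integral over this ring by (5.1). Hence the coefficients of $V$ lie in $\bigcap_{\mathfrak p}\mathcal E_{\mathfrak p}[[\Lambda]]=\mathcal E[[\Lambda]]$. Convergence and the congruence follow from the corresponding $t$-adic statements.

The substitution $(x(w),\psi(w))\mapsto(\lambda^vx(\lambda w),\lambda^{-v}\psi(\lambda w))$ preserves discs, so $V$ has weight one. Invariance holds because the traces do not depend on any choices once $B$ is given. $\Box$

**(5.4) Proposition:** *Let $\zeta$ be an odd constant. Then $(V+\zeta\,dV)*_zV$ has no pole at $z=0$. In particular, $(dV)_{(0)}V=0$.*

**Proof:** We identify the product with a trace over the discs for $p=w(w-z)$. We may work over $\kappa[[t]]$.

*Step 1: Wick's rule as a fixed point problem.* Since $d[\tau]=0$, we have
$$W_\psi+\zeta\,dW_\psi=y^v\exp\big(\zeta\varphi_v-\delta[\tau]-\zeta\,\partial[\tau]\big).$$
Fix $\psi_i\in\Psi_{v_i}$ for $i=1,2$. Denote the even and odd $M$-coordinates of the two factors by $X_i$ and $\Phi_i$.

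Contraction with $y^{v_2}$ and $y^{v_1}$ gives initial values $X_1^0$ and $X_2^0$. These are the jets of $\log(x(w)w^{v_2})$ at $z$ and of $\log(x(w)(w-z)^{v_1})$ at $0$. They define two embeddings of $E_\kappa$ into an algebraic closure $L'$ of $E_\kappa((z))$. Extend them to $L$, once for each pair $(v_1,v_2)$. Taylor's formula then evaluates elements of $L$ at any $X_i\equiv X_i^0\pmod t$.

The remaining $N$-variables enter through exponentials of linear forms. Their contractions therefore translate $Z=(X_1,X_2,\Phi_1,\Phi_2)$ by a vector $\Theta(Z)\equiv0\pmod{t,\zeta}$. If $H(Z)$ is the uncontracted product, Wick's rule gives
$$\sum_I\frac1{I!}\,\partial_Z^I\big(\Theta^IH\big)(Z^0)=\frac{H(Z)}{\operatorname{Ber}(1-\partial\Theta/\partial Z)},\qquad\text{where }Z=Z^0+\Theta(Z).\tag{3}$$
This is Good's form of Lagrange inversion [G]. It is adjoint to the change of variables formula for $Z\mapsto Z-\Theta(Z)$, so it also holds with odd variables. Modulo each power of $t$, only finitely many variables are involved, and the fixed point is unique.

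Write $\psi_1=\psi_1(w-z;X_1)$ and $\psi_2=\psi_2(w;X_2)$, and let $\mathrm j_z,\mathrm j_0$ denote jets at $z$ and $0$. Using $-\operatorname{Res}_w\tau(w)\,dw/(w-w')=\tau(w')$, the fixed point equations become
$$X_1=\mathrm j_z\log(x\psi_2),\qquad X_2=\mathrm j_0\log(x\psi_1),\tag{4}$$
$$\begin{aligned}\Phi_1&=\mathrm j_z\Big(\delta\log x+\Phi_2\,\frac{\partial\log\psi_2}{\partial X_2}\Big),\\ \Phi_2&=\mathrm j_0\Big(\delta\log x+(\Phi_1+\zeta\,\partial X_1)\,\frac{\partial\log\psi_1}{\partial X_1}+\zeta\,\frac{\partial\log\psi_1}{\partial z}\Big).\end{aligned}\tag{5}$$
The Jacobian matrix of $\Theta$ is block triangular, and its even and odd diagonal blocks coincide. So the Berezinian in (3) is $1$.

*Step 2: The fixed points are discs.* Over $L'$, the ring $\mathcal O_p$ is the product of the completions at $z$ and $0$. So (4) says that $\psi=\psi_1\psi_2$ is a disc over $(x,w(w-z))$.

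Conversely, by Hensel's lemma, any such disc over $L'[[t^{1/e}]]$ factors uniquely as $\psi_1\psi_2$, with the factors supported at $z$ and at $0$. Then $\psi_1$ is a disc over the arc $x\psi_2$ at $z$, and $\psi_2$ is a disc over the arc $x\psi_1$ at $0$. Evaluation at either arc is an injection $L[[t]]\to L'[[t^{1/e}]]$. By base change, each $\psi_i$ comes from exactly one element of $\Psi_{v_i}$. Thus pairs of discs correspond bijectively to discs over $(x,w(w-z))$.

*Step 3: The value of $H$.* Put $\tilde\delta=\delta+\zeta\,\partial/\partial z$, where $\partial/\partial z$ is now the derivation of $L'[[t]]$. Applying $\tilde\delta$ to (4) shows that (5) is solved by
$$\Phi_1=\tilde\delta X_1-\zeta\,\partial X_1,\qquad\Phi_2=\tilde\delta X_2.$$
Moreover,
$$y^{v_1}(z)\big(1+\zeta\varphi_{v_1}(z)\big)=y^{v_1}\exp\big(-\tilde\delta[v_1\log(1-z/w)]\big).$$
With $v=v_1+v_2$, the value of (3) is therefore
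$$y^v\exp\big(-\tilde\delta[\log(\psi/w^v)]\big).$$

*Step 4.* Sum over all pairs. By Step 2, this is the sum over the geometric generic points of the disc algebras for $p=w(w-z)$. By (5.1), these algebras are finite over the regular ring $E_\kappa[[z,t]]$. By Step 3, each coefficient of the sum is a combination of traces as in Lemma (5.3), for the derivations $\partial/\partial X$ and $\partial/\partial z$. So it lies in $E_\kappa[[z,t]]$. $\Box$

**(5.5) Proof of Theorem (2.4)(b):** By (5.3), (5.4) and Lemma (3.5), $V$ defines a Maurer–Cartan element $\gamma$ of $\mathfrak g_f$. For $g\in B$, Wick's rule gives
$$g*_wV=\sum_\psi g\big(x(w)\psi(w)\big)\,W_\psi,$$
which has no pole by the definition of a disc. Hence $B\subseteq B_\gamma$. Both are flat with the same special fiber, so $B=B_\gamma$. Now apply Corollary (4.4). $\Box$

## 6 Irreducible components

**(6.1)** Let $R$ be primitive with $k=k(R)\ge1$, and let $\tau$ have degree $R$. Consider graded deformations over $\mathbb C[[\tau]]$ with a basis
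$$\theta_r=x^r\prod_{\eta\in\mathbb C^*}(1-\eta\tau x^{-R})^{-Q_\eta(r)},$$
where the $Q_\eta\subseteq R^\perp\cap R^{*\perp}$ are lattice polytopes, almost all zero. If $k=1$, define $Q_0$ by $\sum_{\eta\in\mathbb C}Q_\eta=P'$, where $P'=P\cap[R=k]$. The following is a form of the uniqueness of polyhedral divisors [AH].

**Lemma:** *If two such deformations are isomorphic as graded deformations, then there is a $c\in\mathbb C$ such that each $Q'_\eta$ is a translate of $Q_{\eta+c}$. For $k\ge2$ we have $c=0$.*

**Proof:** Invert $x^\mu$, where $\mu=kR^*-R$. A basis then consists of the $\theta_r$ with $P'(r)\ge0$. By homogeneity, an isomorphism sends $\theta_r$ to $\theta'_r$ whenever $0\le P'(r)<k$, and it sends $\xi=x^R$ to some $\xi+c\tau$. For $k\ge2$, the identity $\xi=u^kx^{-\mu}$ forces $c=0$.

For $r,r'$ in this range we have $\theta_r\theta_{r'}=\Pi(\xi)\,\theta_{r''}$, with $r''$ in the same range and $\Pi$ a polynomial. The order of $\Pi$ at $\eta\tau$ is $Q_\eta(r+r')-Q_\eta(r)-Q_\eta(r')$. The range meets every class of $M/\mathbb ZR$, so these orders determine $Q_\eta$ up to translation. $\Box$

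**(6.2)** Consider finitely many families $(e_\nu R_\nu,Q_\nu)$ as in (2.2), with $R_\nu$ primitive. Since the versal base may have infinite dimension, we make Altmann's question precise as follows. The families *lie on a common component* if, after the base changes $t=-\tau^{e_\nu}$, they are all induced equivariantly from one graded deformation over a normal $\Lambda$. In the finite-dimensional case, one takes for $\Lambda$ the normalization of a component of the graded versal base.

**Theorem:** *The families $(e_\nu R_\nu,Q_\nu)$ lie on a common component if and only if there is one Laurent polynomial with Newton polytope $P$ which is $(R_\nu,H_\nu)$-mutable for all $\nu$, where $H_\nu$ is some product of $e_\nu$ polynomials with Newton polytope $Q_\nu$. In that case they are induced from one deformation over a smooth base.*

**Proof:** After the base change, the family $(eR,Q)$ has $Q_\eta=Q$ at the $e$-th roots of unity $\eta$.

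Suppose $f$ is $(R,\prod_\eta h_\eta)$-mutable, where each $h_\eta$ has Newton polytope $Q$. Then this family is obtained from (1) by putting
$$p_i=\prod_\eta(1-\eta\tau x^{-R})^{\operatorname{ord}_{h_i}h_\eta}.$$
By (3.6) and Corollary (4.4), it is induced equivariantly from $S_f$. The finitely many families together use only finitely many coordinates.

Conversely, by Theorem (2.4)(b), all the families are induced by graded maps to a single $S_f$. A graded map from $\operatorname{Spf}\mathbb C[[\tau]]$ only involves the ray through $R$, so it is a specialization of (1). Take $c$ from (6.1). For each $e$-th root of unity $\eta$, let $m_{i\eta}$ be the order of $\xi^{n_i}p_i$ at $\xi=(\eta+c)\tau$, and put $h_\eta=\prod_ih_i^{m_{i\eta}}$. By (6.1), each $h_\eta$ has Newton polytope $Q$ up to translation. Their product divides $\prod_ih_i^{n_i}$. $\Box$

**(6.3)** Let $\Gamma\subseteq T$ be a closed subgroup with $\dim(T^1_Y)^\Gamma<\infty$. Let $\mathcal S$ be the miniversal base for the $\Gamma$-equivariant deformations of $Y$, with $\Gamma$ acting trivially on the base.

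**Theorem:** *The normalization of every irreducible component of $\mathcal S_{\rm red}$ is smooth. Together with its family, it is isomorphic to the fixed subspace $S_f^\Gamma$ for some $f\in\mathcal L(P)$. Distinct components have distinct polynomials.*

**Proof:** Recall that the fiber of a classifying map over $0\in\mathcal S$ is the largest subscheme on which the deformation is trivial. Put $S=S_f^\Gamma$.

*Step 1: $S$ is finite-dimensional, and any classifying map $S\to\mathcal S$ is finite.* A non-constant graded arc in $S_f$ gives a non-trivial graded deformation. Otherwise, by (6.1), all roots of the $\xi^{n_i}p_i$ would coincide. They would be zero for $k\ge2$, and also for $k=1$ because of the omitted coordinate. The first non-trivial order of such a deformation is a non-zero class in $T^1_Y$, with degree on the opposite ray. Applied to the coordinate axes, this shows that only finitely many rays contribute to $S$.

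The locus in $S$ where the deformation is trivial is $T$-invariant. If it had positive dimension, cutting it successively with coordinate hyperplanes would give an invariant curve. Its normalization would be a non-constant graded arc, a contradiction.

*Step 2.* Let $a:\tilde Z\to Z$ be the normalization of a component, and let $\ell:\tilde Z\to S$ be the map given by (2.4)(b). Embed $\tilde Z$ in $S\times\widehat{\mathbb A}^q$, using $\ell$ and generators of its maximal ideal. By versality, $a$ extends to a classifying map on $S\times\widehat{\mathbb A}^q$. This space is reduced and irreducible, so the extension factors through $Z$. Restricting it to $S\times0$ gives a finite map $c:S\to Z$.

The maps $c\ell$ and $a$ induce isomorphic deformations, so they pull $\mathfrak m_Z$ back to the same ideal. Hence $c\ell$ is finite and surjective. The multiplicity of this ideal equals both $\deg(c\ell)\cdot e(Z)$ and $\deg(a)\cdot e(Z)$, so $\deg(c\ell)=1$. Since $\dim S=\dim Z$, the map $\ell$ is finite and birational. It is an isomorphism, as $S$ is normal.

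If two components had the same $f$, we could apply the extension argument to their normalizations glued at the closed point. An irreducible subset of $\mathcal S$ would then contain both. $\Box$

**(6.4)** Let $X$ be the toric Fano variety of the spanning fan of $P$. It need not be Gorenstein. Then $Y=\operatorname{Spec}\bigoplus_{j\ge0}H^0(X,-jK_X)$. Let $\Gamma=\mathbb C^*$ define this grading.

The $\Gamma$-equivariant deformations of $Y$ are the $\mathbb Q$-Gorenstein deformations of $X$, that is, those for which all reflexive powers of the dualizing sheaf are flat and commute with base change. In one direction this follows from $H^1(X,-jK_X)=0$. In the other, the dualizing module of a graded deformation $B$ is $B(-1)$. The degrees fixed by $\Gamma$ are the linear functions on $P$. So (6.3) gives the following.

**Corollary:** *Let $X$ be a toric Fano variety of any dimension. Every irreducible component of its reduced $\mathbb Q$-Gorenstein deformation space is determined by a polynomial $f\in\mathcal L(P)$. Its normalization is smooth, with coordinates the mutations $(R,h)$ of $f$ with $R$ linear, one being omitted in each degree with $k(R)=1$.*

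**(6.5) Example:** Let $P$ have the vertices $(0,0),(3,0),(0,2)$, so that $Y$ is the cone over $\mathbb P(1,2,3)$. As functions of $(v_1,v_2)\in P$, the degrees of the three series of families in [A2, (4.4)] are
$$\alpha_p=2-pv_1\ \ (p\ge1),\qquad\beta_p=2-pv_2\ \ (p\ge1),\qquad\gamma_p=3-pv_2\ \ (p\ge2).$$
Consider the polynomial
$$(1+y_1)^3+(2+cy_1)\,y_2+y_2^2.$$
For $c=2$ it is mutable in all these degrees except $\alpha_1$. For $c=3$ it is mutable in all except $\beta_1$ and $\gamma_2$.

Up to rescaling, any polynomial with Newton polygon $P$ that is mutable in degree $\alpha_1$ has the form
$$(1+y_2)^2+cy_1(1+y_2)+c'y_1^2+c''y_1^3,\qquad c''\ne0.$$
Suppose it is also mutable in degree $\beta_1$ or $\gamma_2$, with factor $1+by_1$. The coefficient of $y_2$ gives $c=2b$. The bottom row is $(1+by_1)^2(1+b'y_1)$, which gives $c=2b+b'$. So $b'=0$ and $c''=0$, a contradiction.

By (6.2), a finite set of these families lies on a common component exactly when it does not contain $\alpha_1$ together with $\beta_1$ or $\gamma_2$. This agrees with the two components recorded in [CFP].

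## References

[A1] K. Altmann, The versal deformation of an isolated toric Gorenstein singularity. Invent. Math. 128 (1997).

[A2] K. Altmann, One-parameter families containing three-dimensional toric Gorenstein singularities. In: Explicit birational geometry of 3-folds, LMS Lecture Note Ser. 281 (2000). Paragraph numbers refer to the 1996 arXiv version.

[ACGK] M. Akhtar, T. Coates, S. Galkin, A. Kasprzyk, Minkowski polynomials and mutations. SIGMA 8 (2012).

[AH] K. Altmann, J. Hausen, Polyhedral divisors and algebraic torus actions. Math. Ann. 334 (2006).

[Au] D. Auroux, Mirror symmetry and T-duality in the complement of an anticanonical divisor. J. Gökova Geom. Topol. 1 (2007).

[B] L. Borisov, Vertex algebras and mirror symmetry. Comm. Math. Phys. 215 (2001).

[CFP] A. Corti, M. Filip, A. Petracci, Mirror symmetry and smoothing Gorenstein toric affine 3-folds. arXiv:2006.16885.

[CHP] A. Corti, P. Hacking, A. Petracci, Smoothing Gorenstein toric Fano 3-folds. arXiv:2412.06500.

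[CKPT] T. Coates, A. Kasprzyk, G. Pitton, K. Tveiten, Maximally mutable Laurent polynomials. arXiv:2107.14253.

[D] P. Deligne, Équations différentielles à points singuliers réguliers. Lecture Notes in Math. 163 (1970).

[F1] M. Filip, Laurent polynomials and deformations of non-isolated Gorenstein toric singularities. arXiv:2504.04486.

[F2] M. Filip, Minkowski decompositions and universal equivariant deformations of toric pairs. arXiv:2610.10230.

[FZ] M. Filip, A. Zalar, Unobstructedness of affine Gorenstein terminal toric fourfolds. arXiv:2608.24424.

[G] I. J. Good, Generalizations to several variables of Lagrange's expansion, with applications to stochastic processes. Proc. Cambridge Philos. Soc. 56 (1960).

[I] N. Ilten, Mutations of Laurent polynomials and flat families with toric fibers. SIGMA 8 (2012).

[IM] D. Iacono, M. Manetti, An algebraic proof of Bogomolov–Tian–Todorov theorem. In: Deformation spaces, Vieweg+Teubner (2010).

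[K] V. Kac, Vertex algebras for beginners, 2nd ed. AMS (1998).

[KY] S. Keel, T. Y. Yu, The Frobenius structure theorem for affine log Calabi–Yau varieties containing a torus. Ann. of Math. 198 (2023).

[LZ] B. Lian, G. Zuckerman, New perspectives on the BRST-algebraic structure of string theory. Comm. Math. Phys. 154 (1993).
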